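\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand\C{\mathbb{C}}
\newcommand\CDach{\widehat{\C}}
\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\Sp{\mathbb{S}}
\newcommand\cF{\mathcal{F}}
\newcommand\cN{\mathcal{N}}
\newcommand\cB{\mathcal{B}}
\newcommand\cT{\mathcal{T}}
\newcommand\cV{\mathcal{V}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hex}{\operatorname{Hex}}
\setenumerate[1]{label=\upshape(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
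\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Extending Semi-Hyperbolic Rational Maps to the 3-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider rational maps $f\colon\CDach\to\CDach$ that have no parabolic cycle and no recurrent critical point in the Julia set. Regarding $\CDach$ as the unit sphere in $\Sp^3=\R^3\cup\{\infty\}$, we prove that every such map is the restriction of a uniformly quasi-regular map $F\colon\Sp^3\to\Sp^3$. This covers all hyperbolic and all postcritically finite rational maps, polynomials included, with any number of attracting cycles. The result is a dynamical counterpart of Ahlfors' extension theorem for quasi-conformal maps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about realizing the dynamics of a rational map inside a dynamical system of the $3$-sphere whose iterates have bounded distortion.

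For a single homeomorphism the extension problem is classical. Beurling and Ahlfors extended quasi-symmetric maps of the line to the plane \cite{BA}, and Ahlfors extended quasi-conformal maps of the plane to space \cite{Ah}. The next dimension is due to Carleson \cite{Ca}, and the general case to Tukia and V\"ais\"al\"a \cite{TV82}.

In dynamics one needs a single bound for the distortion of all iterates. Quasi-regular maps with this property are called \emph{uniformly quasi-regular}. They have a Fatou--Julia theory, but in dimension three they are hard to construct. The two basic methods are the conformal traps of Iwaniec and Martin \cite{IM}, which give Cantor Julia sets, and Mayer's construction from crystallographic groups \cite{May}. Examples with infinitely many Fatou components have appeared only recently, see \cite{MP} and \cite{FM1}. It is therefore natural to ask how much of the dynamics of rational maps can be found in dimension three. In other words, which rational maps have a uniformly quasi-regular extension?

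Mayer extended Latt\`es maps to $\Sp^3$ \cite{May}. Martin extended a class of hyperbolic maps with Cantor Julia set \cite{Ma04}. He also showed that an extension \emph{which preserves the unit ball} rarely exists. There is none if $f$ has a super-attracting cycle, in particular if $f$ is a polynomial, and there is none if $f$ has two attracting periodic points. Meyer and M\"unch \cite{MM} treated postcritically finite maps whose Julia set is $\CDach$. Their extension is defined on a neighborhood of $\CDach$, and its iterates are defined on neighborhoods that shrink to $\CDach$.

We will consider rational maps $f$ of degree at least two such that
\begin{itemize}
\item $f$ has no parabolic cycle, and
\item no critical point in the Julia set $J(f)$ is recurrent.
\end{itemize}
Such maps are called \emph{semi-hyperbolic} \cite{CJY}. Our main result is the following.

\begin{theorem}\label{thm:main}
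Let $f\colon\CDach\to\CDach$ be a semi-hyperbolic rational map. Then there are a map $F\colon\Sp^3\to\Sp^3$ with $F|_{\CDach}=f$ and a constant $K\geq1$ such that $F^k$ is $K$-quasi-regular for all $k\in\N$. Moreover, $J(F)\cap\CDach=J(f)$.
\end{theorem}

\begin{corollary}
Every hyperbolic rational map and every postcritically finite rational map extends to a uniformly quasi-regular map of $\Sp^3$.
\end{corollary}

So for semi-hyperbolic maps all of Martin's obstructions disappear once the ball is no longer required to be invariant. The basilica, the rabbit and all hyperbolic Sierpi\'nski carpets occur, with their dynamics, as sections of Julia sets in $\Sp^3$. One cannot ask for $J(F)=J(f)$ in general, since Fletcher and Martin showed that a quasi-circle is never the Julia set of a uniformly quasi-regular map of $\Sp^3$ \cite{FM2}. We do not decide which maps with parabolic cycles or recurrent critical points extend. For example, the map $z+1/z$ discussed in \cite{FMac} is not covered.

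Near $J(f)$ we use the two ideas of \cite{MM}: the distance to $\CDach$ is multiplied by the derivative of $f$, and $f$ is replaced by a winding map near its critical points. The new difficulty is caused by the Fatou set. Distinct basins of $F$ have to be separated, so $J(F)$ must contain separating sets that leave $\CDach$. Orbits on these sets come back close to $J(f)$ again and again, and every excursion may add distortion. We build the separating surfaces from a Latt\`es map. Then we fold them at infinitely many scales, in such a way that every complete excursion becomes a M\"obius transformation.

The folding is inspired by the corrugations of Nash and Kuiper \cite{Na,Ku}, their piecewise linear version \cite{BZ}, and the snowspheres in \cite{Me}. The treatment of super-attracting cycles uses Mayer's power maps, Alexander's construction of branched covers \cite{Al}, and the trap method of \cite{IM,Ma97}.

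\subsection{Organization of the paper}
Sections \ref{sec:notation} and \ref{sec:background} contain notation and the results that we quote. In Section~\ref{sec:prelim} we construct a preliminary extension $G$. It is defined outside a finite union $V$ of small cylinders, and its iterates have bounded distortion. In Section~\ref{sec:extension} we carry out the folding and fill in $V$. This proves Theorem~\ref{thm:main} under the assumption that no critical point is periodic. That assumption is removed in Section~\ref{sec:super}.

\section{Notation}\label{sec:notation}

We regard $\CDach$ as the unit sphere in $\Sp^3=\R^3\cup\{\infty\}$. The pair $(z,y)\in\CDach\times\R$ stands for the point $e^yz$, and $y=\pm\infty$ are the points $\infty$ and $0$. These coordinates are conformal. We call $z$ the \emph{base point} and $y$ the \emph{height}.

For $x=(u,v)\in\C\times\R=\R^3$ we write $\abs x$ for the Euclidean norm, and we put $\norm x=\max\{\abs u,\abs v\}$. For a linear map $A$ we write $\norm A$ for the operator norm. The \emph{distortion} of $A$ is $K(A)=\norm A\,\norm{A^{-1}}$. Balls and disks are denoted by $B(x,r)$. We write $a\lesssim b$ if $a\leq Cb$ for a constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$.

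Throughout, $f$ is a semi-hyperbolic rational map, $J$ is its Julia set and $\cF$ is its Fatou set. We denote by $f^\#$ the norm of the derivative with respect to a smooth conformal metric on $\CDach$, which is chosen in Section~\ref{sec:local}. This choice affects distortion only by a bounded factor.

\section{Background}\label{sec:background}

\subsection{Quasi-regular maps}
A continuous map $F$ from a domain in $\Sp^3$ to $\Sp^3$ is \emph{$K$-quasi-regular} if it lies in $W^{1,3}_{\rm loc}$ and satisfies $\det DF>0$ and $K(DF)\leq K$ almost everywhere. If it is also injective, it is \emph{$K$-quasi-conformal}.

We use the following facts from \cite{Ri,Va}. Quasi-regular maps are open and discrete, their branch sets are null sets, and images and pre-images of null sets are null sets. Compositions are quasi-regular, and the chain rule holds almost everywhere. So a quasi-regular map $F\colon\Sp^3\to\Sp^3$ is uniformly quasi-regular as soon as $K(DF^k(x))$ is bounded for all $k$ and almost all $x$. All statements about derivatives of non-smooth maps are meant almost everywhere. A sequence of $K$-quasi-conformal homeomorphisms of $\Sp^3$ that agree at three points has a subsequence converging to a quasi-conformal homeomorphism, with distortion bounded in terms of $K$.

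We need the quasi-conformal Schoenflies theorem of Gehring \cite{Ge}.

\begin{theorem}\label{thm:schoenflies}
Every quasi-conformal embedding of $\CDach\times(-1,1)$ into $\Sp^3$ agrees on $\CDach\times[-\frac12,\frac12]$ with a quasi-conformal homeomorphism of $\Sp^3$.
\end{theorem}

We also need Sullivan's annulus theorem in the following form.

\begin{theorem}\label{thm:annulus}
For $K\geq1$ and $R>1$ there is $K'$ with the following property. For every $K$-quasi-conformal embedding $\Psi\colon B(0,R)\to\Sp^3$ there is a $K'$-quasi-conformal embedding of $B(0,R)$ which agrees with $\Psi$ outside a compact subset and is a M\"obius transformation on $B(0,1)$.
\end{theorem}

This follows from \cite[Theorem 5.8]{TV81}. One normalizes $\Psi$ by a M\"obius transformation, and interpolates between $\Psi$ on an outer shell and a small multiple of the identity on $B(0,1)$.

Finally, we use two facts from topology. By the \emph{disk theorem}, two orientation-preserving smooth embeddings of a closed $n$-ball into a connected oriented $n$-manifold differ by a compactly supported isotopy \cite[Chapter~8]{Hi}. By \emph{Alexander's theorem}, a piecewise linear $2$-sphere in $\R^3$ bounds a piecewise linear ball \cite[Chapter~17]{Mo}.

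\subsection{Semi-hyperbolic maps}
The Fatou set of $f$ is the union of the basins of finitely many attracting cycles. This follows from the classification of Fatou components and the work of Ma\~n\'e \cite{Man}. We use Ma\~n\'e's theorem in the form given in \cite{ST}.

\begin{theorem}\label{thm:mane}
There is $D\in\N$ such that for every $\epsilon>0$ there is $r>0$ with the following property. If $x\in J$, $k\geq0$, and $O$ is a component of $f^{-k}(B(x,2r))$, then $\diam O\leq\epsilon$ and $f^k|_O$ has degree at most $D$. Moreover, $\diam O\to0$ as $k\to\infty$, uniformly in $x$ and $O$.
\end{theorem}

\subsection{The triangular pillow}\label{sec:pillow}
Tile $\C$ by equilateral triangles, one of which has the vertices $0$, $100$, $100e^{i\pi/3}$. Let $u_0$ be the center of this triangle. Subdividing each tile into $4^n$ congruent triangles gives the \emph{grid triangles of level $n$}. For a grid triangle $S$ let $S^{(j)}$ be its image under the homothety of ratio $(-2)^{-j}$ about its center. This is again a grid triangle. For $0<\kappa\leq1$ the \emph{bipyramid} over $S$ is
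\[
P_\kappa(S)=\{(u,v):u\in S,\ \abs v\leq\kappa\dist(u,\partial S)\}.
\]
Nested triangles have nested bipyramids.

Let $\Gamma$ be the group generated by the rotations of order three about the vertices of level $0$. The quotient $\Delta=\C/\Gamma$ is a flat sphere glued from two triangles, and it has three cone points. For $d\in\N$ the map $u\mapsto du$ induces a map $L_d\colon\Delta\to\Delta$. We put $L=L_4$. This Latt\`es map sends grid triangles of level $n+2$ onto grid triangles of level $n$.

The translation by $3u_0$ belongs to $\Gamma$, so $L(u_0+u)=u_0+4u$. We call the other fifteen pre-images of $u_0$ under $L$ the \emph{poles}. They are centers of triangles of level $2$. Let $\cV$ be the set of all $u\in\C$ such that $u_0+u$ is a vertex of some level. It is dense, and it is invariant under multiplication by $4$ and by $1/4$.

\section{A preliminary extension}\label{sec:prelim}

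\subsection{Outline}
We start with an extension $F_0$ defined near $\CDach$ which pushes points away from $J$. These points will be attracted either to an attracting cycle of $f$, or to a fixed point far from $\CDach$. The two kinds of behavior are separated by the graph of a function $w$ over $\cF$ and by its mirror image. We call this graph the \emph{wall}.

Above an attracting cycle the wall would be contracted along itself while it repels nearby points. This is incompatible with bounded distortion. We therefore insert there a tiny copy of the map $(u,v)\mapsto(Lu,4v)$. The resulting map $G$ is left undefined on a small cylinder around each pole, and $V$ is the union of these cylinders. We will show that the iterates of $G$ have bounded distortion as long as they are defined.

The size $\eta$ of the inserted copy is the last constant to be chosen. All constructions in Sections~\ref{sec:prelim} and~\ref{sec:extension} are described for $y\geq0$, and are extended to $y\leq0$ by reflection. If $\cF=\emptyset$, then all sets related to the wall are empty.

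\subsection{Local coordinates and the winding map}\label{sec:local}
Near a critical point $c$ of local degree $d$ and near $f(c)$ we choose holomorphic coordinates, both called $\xi$, in which $f$ is $\xi\mapsto\xi^d$. On a super-attracting cycle B\"ottcher's theorem lets us choose one coordinate at each point so that every step has this form, with $d=1$ at the non-critical points.

We choose the conformal metric to be $\abs{d\xi}$ near the super-attracting cycles, and such that $f^\#<1$ on all other attracting cycles. Around the attracting periodic points $p$ we choose small smoothly bounded disks $U_p$ with disjoint closures and $f(\overline U_p)\subset U_{f(p)}$. On super-attracting cycles we take them round in the coordinate $\xi$. Let $U$ be their union.

Fix a smooth convex function $\mu_0$ on $[0,\infty)$ with $\mu_0=\frac12$ on $[0,\frac14]$ and $\mu_0(r)=r$ for $r\geq1$. Put $\mu(r,s)=s\mu_0(r/s)$ and $\mu(r,0)=r$. Then
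\[
\max\{r,s/2\}\leq\mu(r,s)\leq\max\{r,s\}.
\]
Let $W_d(re^{i\alpha})=re^{id\alpha}$ be the winding map. For small $s\geq0$ we define near each critical point
\[
f_s(\xi)=W_d(\xi)\,\mu(\abs\xi,s)^{d-1},\qquad
\lambda_s(\xi)=\frac{f^\#(\xi)}{\abs\xi^{d-1}}\,\mu(\abs\xi,s)^{d-1}.
\]
Outside the disks $\{\abs\xi\leq s\}$ we put $f_s=f$ and $\lambda_s=f^\#$. For $s>0$ the function $\lambda_s$ is smooth and positive. The map $f_s$ is a local diffeomorphism except at the critical points, near which it is a multiple of $W_d$. For small $\abs y$ let
\[
F_0(z,y)=\big(f_{\abs y}(z),\ \lambda_{\abs y}(z)\,y\big).
\]

This map extends $f$ and is quasi-regular near $\CDach$. We only have to check this near a critical point. There $\mu=\mu(\abs\xi,\abs y)$ is a norm on $\R^3$. If the smooth positive function $f^\#/\abs\xi^{d-1}$ is constant, then $F_0$ is the composition of $(\xi,y)\mapsto(W_d(\xi),y)$, the radial stretch $x\mapsto\mu^{d-1}x$, and a linear map. So all singular values of $DF_0$ are comparable to $\mu^{d-1}$. In general $DF_0$ differs from this by $O(\mu^d)$.

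\begin{lemma}\label{lem:julia}
There are $r,s_*>0$, $K\geq1$ and a sequence $\epsilon_k\to0$ with the following property. Let $(z_j,y_j)$, $0\leq j\leq k$, satisfy $\dist(z_j,J)\leq r$ and $0<y_j\leq s_*$. Suppose that for each $j<k$ there is $s\in[y_j/2,y_j]$ with
\[
z_{j+1}=f_s(z_j)\quad\text{and}\quad y_{j+1}\geq\lambda_s(z_j)y_j.
\]
Then $y_0\leq\epsilon_k$. If the sequence is an orbit of $F_0$, then $K(DF_0^k(z_0,y_0))\leq K$.
\end{lemma}

\begin{proof}
We have $\lambda_s(z)\asymp\prod_c\max\{\dist(z,c),s\}^{\deg(f,c)-1}$, where $c$ runs over the critical points, and $\dist(f_s(z),f(z))\lesssim s\lambda_s(z)$. Hence there is $C$ such that
\begin{equation}\label{eq:onestep}
f(B(z_j,My_j))\subset B(z_{j+1},CM^{2\deg f}y_{j+1})\quad\text{for all }M\geq1.
\end{equation}
Take $r$ from Theorem~\ref{thm:mane}, with $\epsilon$ so small that all the components $O$ are simply connected. Let $O_k=B(x,2r)$, where $x\in J$ is closest to $z_k$. Going backwards, let $O_j$ be the component of $f^{-1}(O_{j+1})$ containing $z_j$, and put $M_j=\dist(z_j,\partial O_j)/y_j$. Call $j<k$ \emph{singular} if $O_j$ contains a critical point. There are at most $\log_2D$ singular indices.

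We show by descending induction that $O_i$ is defined and $M_i$ is as large as we wish, if $s_*$ is small. We have $M_k\geq r/s_*$. If $M_{i+1}\geq C$, then $O_i$ is defined by \eqref{eq:onestep}, and
\begin{equation}\label{eq:M1}
M_i\geq(M_{i+1}/C)^{1/(2\deg f)}.
\end{equation}
Suppose that $i$ is not singular. Let $j>i$ be the next singular index, or $j=k$ if there is none. For $i\leq l<j$ the number $M_l$ is large and $O_l$ contains no critical point, so $z_l$ lies outside the disks $\{\abs\xi\leq y_l\}$. Thus $z_j=f^{j-i}(z_i)$ and $y_j\geq(f^{j-i})^\#(z_i)y_i$. Since $f^{j-i}\colon O_i\to O_j$ is conformal, Koebe's theorem gives
\begin{equation}\label{eq:M2}
M_i\gtrsim M_j.
\end{equation}
So $M_i$ is estimated in terms of $M_k$ by at most $2\log_2D+1$ applications of \eqref{eq:M1} and \eqref{eq:M2}. This completes the induction. In particular $y_0\leq\diam O_0$, which gives the first statement.

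Now consider an orbit of $F_0$ and indices $i<j$ as above. With $\gamma=f^{j-i}$ we have $F_0^{j-i}(z,y)=(\gamma(z),\gamma^\#(z)y)$ near $(z_i,y_i)$. By Koebe's theorem $y_i\abs{\nabla\log\gamma^\#(z_i)}\lesssim1$, so this map has bounded distortion. The orbit consists of boundedly many such pieces and boundedly many single steps.
\end{proof}

\subsection{The wall}
Let $X_0=f^{-n}(\overline U)$ and $X_1=f^{-1}(X_0)$. Here $n$ is so large that $\inte X_0$ contains all critical points in $\cF$ and all $z$ with $\dist(z,J)\geq r$. These sets are compact subsets of $\cF$, and $f(X_i)\subset\inte X_i$. Let $\chi$ be a smooth function with $\chi=0$ on $X_0$ and $\chi=1$ outside $X_1$. For a constant $w_0>0$ we define
\[
w(z)=w_0\exp\Big(-\sum_{j\geq0}(\chi\log f^\#)(f^j(z))\Big),\qquad z\in\cF.
\]
The sum is locally finite, so $w$ is smooth. We have $w=w_0$ on $X_0$, and $w\circ f=f^\#w$ on $\cF\setminus\inte X_1$.

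\begin{lemma}\label{lem:w}
There is $c_0>0$, independent of $w_0$, such that for $z\in\cF\setminus X_0$ the disk $B(z,c_0w(z)/w_0)$ lies in $\cF\setminus f(X_0)$. In particular, it contains no postcritical point, and $w\lesssim w_0\dist(\cdot,J)$ on $\cF$.
\end{lemma}

\begin{proof}
The set $f(X_0)$ is forward invariant and contains all postcritical points in $\cF$. Let $k\geq0$ be minimal with $f^k(z)\in X_1$. Then $f^k(z)\notin X_0$, so a disk of definite radius about $f^k(z)$ lies in $\cF\setminus f(X_0)$. It pulls back univalently to a neighborhood of $z$ in $\cF\setminus f(X_0)$. Since $w(z)\asymp w_0/(f^k)^\#(z)$, the claim follows from Koebe's theorem.
\end{proof}

Over $\cF$ we use the coordinates
\[
t=y/w(z)\quad\text{and}\quad\tau=t-1 .
\]
For $z\in J$ and $y>0$ we put $t=\tau=\infty$. The \emph{wall} is the set $\{\tau=0\}$.

We now choose small constants $s_1\gg w_0\gg s_0$, in this order. In particular $2s_1\leq s_*$, the disks $\{\abs\xi\leq s_1\}$ around the critical points lie in $X_0$ or are disjoint from $X_1$, and $2w\leq s_1$. We also require that every composition of $n+2$ maps $f_s$ with $s\leq s_0$ sends $X_1$ into $U$. Let $\varphi\colon\cF\to\cF$ be equal to $f_{s_0}$ on $X_1$ and to $f$ elsewhere. Define
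\[
G_1(z,y)=(f_s(z),Y(z,y)),\qquad
s=\begin{cases}\min\{y,s_0\},&z\in X_1,\\ \min\{y,s_1\},&z\notin X_1,\end{cases}
\]
where
\[
Y(z,y)=\begin{cases}
\lambda_y(z)\,y,&\text{if }s=y,\\
y\,w(\varphi(z))/w(z),&\text{if }z\in X_1\text{ and }w(z)/4\leq y\leq s_1,\\
y+1,&\text{if }y\geq2s_1.
\end{cases}
\]
On the remaining intervals $Y(z,\cdot)$ is affine. It is increasing there by the choice of the constants.

The definitions agree over $\partial X_1$, because $w\circ f=f^\#w$ there. Where $s=y$ we have $G_1=F_0$. Elsewhere the base map is $f_{s_0}$ or $f_{s_1}$, and $Y$ is Lipschitz with $\partial_yY$ bounded below. So $G_1$ is a quasi-regular map of $\Sp^3$.

\begin{lemma}\label{lem:G1}
If $\frac14\leq t\leq2$, then $G_1$ is given by $(z,t)\mapsto(\varphi(z),t)$. The sets $\{0\leq t\leq\frac14\}$ and $\{t\geq2\}$ are forward invariant.
\end{lemma}

\begin{proof}
This follows from the formulas and from $w\circ f=f^\#w$, unless $z$ lies in the disk $\{\abs\xi\leq s\}$ around a critical point in $J$. In that case $y\gtrsim\dist(z,J)$ and $Y\gtrsim s^d\gtrsim\dist(f_s(z),J)$. By Lemma~\ref{lem:w} we then have $t>2$ at the point and at its image, since $w_0$ is small.
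\end{proof}

We install a conformal trap at $y=\infty$. The map $G_1$ sends $\{y>2\}$ onto $\{y>3\}$, and it has a smooth inverse branch on some closed round ball in $\{y>3\}$. By the disk theorem we may pre-compose $G_1$ with a diffeomorphism supported in $\{y>2\}$, so that it maps $\{y\geq3\}$ onto this ball by a M\"obius transformation. We keep the name $G_1$.

\subsection{Coordinates above the attracting cycles}
Let $p'$ be the periodic pre-image of the attracting periodic point $p$. Choose a closed disk $U_p'\subset U_p$ and an orientation-preserving diffeomorphism $\zeta$ from $U'_p$ onto the closed unit disk such that
\[
f(U_{p'})=\{\abs\zeta<\tfrac12\}\quad\text{and}\quad\abs{\zeta(p)}>\tfrac14 .
\]
We suppress the index $p$. So a set described in terms of $\zeta$ has one copy for each $p$, and our maps send the copy at $p'$ to the copy at $p$.

\begin{lemma}\label{lem:psi}
There are $\rho\in(0,\frac18)$ and a smooth isotopy $\vartheta_s$, $0\leq s\leq1$, compactly supported in $U$ and starting at the identity, such that $\psi=\varphi\circ\vartheta_1$ has the following properties.
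\begin{enumerate}
\item We have $\abs{\psi(\zeta)}\leq\abs\zeta/2$ for $\abs\zeta\leq1$, and $\psi(\zeta)=\zeta/4$ for $\abs\zeta\leq2\rho$.
\item For a critical point $c$ of $\psi$, let $\zeta_c$ be the first point of its orbit in $\{\abs\zeta\leq2\rho\}$. Then either $\zeta_c=0$, or $\abs{\zeta_c}>\rho/2$ and $1/\zeta_c\in\cV$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\varphi\colon U_{p'}\to f(U_{p'})$ has a smooth inverse branch on $\{\abs\zeta\leq\frac14\}$. By the disk theorem we can arrange that $\psi(\zeta)=\zeta/4$ for $\abs\zeta\leq1$. Every orbit in $\cF$ then enters this disk. Choose $\rho$ so that each critical orbit which avoids $0$ has exactly one point in the annuli $\{2\rho<\abs\zeta<8\rho\}$. Now pre-compose with a diffeomorphism close to the identity and supported in these annuli, which moves those points into the dense set $\{1/\zeta\in\cV\}$.
\end{proof}

Over $\{\abs\zeta\leq1\}$ we write $x=(\zeta,\tau)$. Let $\alpha(\tau)\in[0,1]$ be smooth, equal to $1$ for $\abs\tau\leq\frac12$ and to $0$ for $\abs\tau\geq\frac34$. Let $e(x)\in[\frac14,1]$ be smooth and non-decreasing in $\abs\tau$, with $e=\frac14$ on $\{\norm x\leq\rho\}$ and $e=1$ outside $\{\norm x\leq2\rho\}$. In the coordinates $(z,\tau)$ we put
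\[
G_2(z,\tau)=G_1\big(\vartheta_{\alpha(\tau)}(z),\,e\tau\big)
\]
over $U$, and $G_2=G_1$ elsewhere. Then $G_2(z,\tau)=(\psi(z),e\tau)$ for $z\in\cF$ and $\abs\tau\leq\frac12$. In particular $G_2(x)=x/4$ for $\norm x\leq\rho$.

We will use the quasi-conformal involution
\[
I(u,v)=(\bar u,v)/\norm{(u,v)}^2 .
\]
For $\abs v\leq\abs u$ it equals $(1/u,v/\abs u^2)$, so there it maps vertical segments to vertical segments.

\begin{lemma}\label{lem:h0}
There are $b\in(0,\rho/100)$ and a bi-Lipschitz homeomorphism $h_0$ of $\Sp^3$, supported in $\{\norm x<\frac12\}$, with the following properties. The map $h_0\circ I$ is a M\"obius transformation on $I(\{b/4\leq\norm x\leq4b\})$. The map $h_0$ is a smooth local diffeomorphism outside a compact subset of $\{\abs\tau=\abs\zeta>0\}$.
\end{lemma}

\begin{proof}
The radial map $x\mapsto x\norm x^2/\abs x^2$ sends $I(u,v)$ to $(\bar u,v)/\abs{(u,v)}^2$. Replace the exponent $2$ by a slowly varying smooth function of $\log\abs x$, which is $2$ on the shell and vanishes near $0$ and for $\abs x\geq\rho$. This is possible for small $b$. Then post-compose with a diffeomorphism that is a M\"obius transformation as a function of $x$ on $\{\norm x\leq\rho\}$. It exists by the disk theorem.
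\end{proof}

\subsection{Inserting the Latt\`es map}
Near $u_0$ we use the flat coordinate $u$ on $\Delta$ centered at $u_0$. Choose a bi-Lipschitz homeomorphism $\theta\colon\Delta\to\C\cup\{\infty\}$ with $\theta(u)=1/u$ for $\abs u\leq4$, such that $\theta^{-1}(0)$ is a cone point. We take $\theta$ to be a diffeomorphism away from the cone points, and of the form $(r,\alpha)\mapsto(r,3\alpha)$ in polar coordinates near each of them.

Put $g=1/\mu_0(\abs\theta)$. Then $g=\abs u$ for $\abs u\leq1$, and $1\leq g\leq2$ on the rest of $\Delta$. Moreover $g\leq\abs u$ for $\abs u\leq4$, and $g=2$ on the rest of $\Delta$. Hence
\begin{equation}\label{eq:g}
g\circ L\leq4g\ \text{ on }\Delta,\qquad g\circ L\leq2g\ \text{ on }\{\abs\theta\leq1\}.
\end{equation}
On $\Delta\times(-1,1)$ define $\Theta=I$ where $\abs u\leq1$, and
\begin{equation}\label{eq:Theta}
\Theta(u,v)=\big(\theta(u),\,v/g(u)^2\big)
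\end{equation}
elsewhere. This is a quasi-conformal embedding, since the first part is mapped into $\{\norm x\geq1\}$ and the second into $\{\norm x<1\}$. Formula \eqref{eq:Theta} holds on the whole set $\{\abs v\leq g(u)/4\}$. By Theorem~\ref{thm:schoenflies} we can change $\Theta$ where $\abs v>\frac12$, so that it becomes a quasi-conformal homeomorphism from the two-point compactification of $\Delta\times\R$ onto $\R^3\cup\{\infty\}$.

Let $\beta$ be the odd function with $\beta(v)=4v$ on $[0,1]$ and $\beta(v)=v+3$ for $v\geq1$. Put
\[
E(u,v)=(Lu,\beta(v)),\qquad\iota=\eta\,\Theta,\qquad\delta=\frac\eta{4b}.
\]
Here $\eta$ is a small power of $\frac14$. The quasi-regular map $\iota\circ E\circ\iota^{-1}$ equals $x/4$ for $\norm x\geq8\eta$. In a suitable flat coordinate at a pole $a$ we have
\begin{equation}\label{eq:pole}
\iota(E(a+u,v))=\tfrac\eta4I(u,v)\quad\text{for }\norm{(u,v)}\leq\tfrac18 .
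\end{equation}
Define
\[
V_a=\iota\big(\{(a+u,v):\norm{(u,v)}<\delta\}\big),\qquad\cB=\{\norm x\leq b\}.
\]
Let $V$ be the union of all copies of all sets $V_a$ and of their mirror images. On $\Sp^3\setminus V$ we define
\[
G_3=\iota\circ E\circ\iota^{-1}\ \text{ on }\{\norm x\leq\rho\}\setminus V,\qquad G_3=G_2\ \text{ elsewhere}.
\]
By \eqref{eq:pole} we have $G_3(\cB\setminus V)\subset\cB$ and $G_3(\partial V_a)\subset\partial\cB$.

We measure the distance to the wall by
\[
\nu=\tau/m,\quad\text{where }m=\mu(\abs\zeta,\eta)\text{ over }\{\abs\zeta\leq1\}\text{ and }m=1\text{ elsewhere}.
\]

\begin{lemma}\label{lem:monotone}
The map $G_3$ preserves the sign of $\nu$, and $\abs{\nu\circ G_3}\geq\min\{\abs\nu,\frac14\}$. Where $\abs\zeta\leq\eta$ we have $\abs{\nu\circ G_3}\geq\min\{2\abs\nu,\frac14\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:Theta}, the map $\iota$ identifies $\{\abs v\leq g(u)/4\}$ with $\{\abs\nu\leq\frac14\}$, and there $\nu=v/g(u)$. So on $\{\norm x\leq\rho\}$ the lemma follows from \eqref{eq:g}.

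Consider a point outside this set, and mark the values at its image by a prime. Note that $m\leq1$. If $\abs\tau\geq\frac12$, then $\abs{\tau'}\geq\frac12$ by Lemma~\ref{lem:G1}. Let $\abs\tau\leq\frac12$. If $\abs\zeta\leq\rho\leq\abs\tau$, then $\abs{\tau'}\geq\rho/4\geq m'$. If $\rho\leq\abs\zeta\leq2\rho$, then $\abs{\tau'}\geq\abs\tau/4$ and $m'=m/4$. In all other cases $\tau'=\tau$ and $m'\leq m$. The sign is preserved in each case.
\end{proof}

\subsection{Defining the map $G$}
Let $\cN=\{\abs\nu\leq\frac18\}$. It contains the closure of each $V_a$ in its interior. Choose a bi-Lipschitz homeomorphism $H$ with the following properties.
\begin{itemize}
\item It preserves every vertical line and moves no point towards the wall.
\item It is the identity on $\cN$, where $y\leq s_0/2$ or $y\geq2$, and over the complement of $\{\abs\zeta<1\}$.
\item Over $\{\abs\zeta\leq\frac12\}$ it maps $\{\nu\leq-\frac14\}$ into $\{y\leq s_0\}$ and $\{\nu\geq\frac14\}$ into $\{y\geq1\}$.
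\end{itemize}
One may take $H$ piecewise linear in $y$, and interpolate linearly with the identity over $\{\frac12\leq\abs\zeta\leq1\}$. We define
\[
G=G_3\circ H\colon\Sp^3\setminus V\to\Sp^3 .
\]
This map is quasi-regular and extends $f$. Lemma~\ref{lem:monotone} holds for $G$ as well. In particular, an orbit that has left $\cN$ never returns to it.

\begin{proposition}\label{prop:G}
Let $Z$ be a neighborhood in $\Sp^3$ of the set of periodic critical points of $f$, with $Z=\emptyset$ if there are none. Then there is $K$ such that $K(DG^k(x))\leq K$ whenever $x,\dots,G^{k-1}(x)\notin V\cup Z$.

Moreover, every compact subset of $\{z\in\cF,\ y\geq0,\ \nu\leq-\frac18\}$ converges uniformly to the attracting cycles of $f$.
\end{proposition}

The constant $K$ depends on $\eta$, which will do no harm.

\begin{proof}
A bounded number of steps contributes bounded distortion. Once $y\geq2s_1$, the orbit reaches $\{y\geq3\}$ within three steps, and from then on $G$ is a M\"obius transformation. Before that, it passes in order through some of the following stages.

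1. \emph{The base point is not in $X_1$.} Then Lemma~\ref{lem:julia} applies. Until the first time with $y>s_1$ we have an orbit of $F_0$, so the distortion is bounded. After that time the stage has bounded length, because $\epsilon_k\to0$.

2. \emph{The base point is in $X_1$, but not in $\{\abs\zeta\leq\frac12\}$.} This lasts at most $n+3$ steps. Afterwards the base point stays in $\{\abs\zeta\leq\frac12\}$.

3. \emph{The orbit is in $\cN$.} After boundedly many steps $\norm x\leq\rho$. From then on $\iota$ conjugates $G$ to $(u,v)\mapsto(Lu,4v)$, which is conformal almost everywhere.

4. \emph{We have $\frac18\leq\abs\nu<\frac14$.} Each step within this stage at least halves $\abs\zeta$, as long as $\abs\zeta\geq\eta$. A step with $\abs\zeta\leq\eta$ ends the stage by Lemma~\ref{lem:monotone}. So its length is bounded.

5. \emph{We have $\abs\nu\geq\frac14$.} If $\nu>0$, then $H$ lifts the point to $\{y\geq1\}$. If $\nu<0$, then the orbit enters the invariant set $U\times[0,s_0]$, where $G=F_0\circ H$. There $y$ never increases, and it decreases by a definite factor in each period. After boundedly many steps $y\leq s_0/2$ and $G=F_0$. The orbit then converges uniformly to the cycle. If the cycle is super-attracting, the orbit enters $Z$ in bounded time. Otherwise $F_0^k(z,y)=(f^k(z),(f^k)^\#(z)y)$, where $f^k$ is univalent on $U_p$ and $z\in f(U)$. This has bounded distortion by Koebe's theorem.

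The second statement follows from the same list, since a compact subset of $\cF$ enters $X_1$ in bounded time.
\end{proof}

\section{Definition and uniform quasi-regularity of the extension}\label{sec:extension}

If we fill in $V$ by \eqref{eq:pole}, then $V_a$ is mapped onto the outside of a copy of $\cB$. Orbits can then visit $V$ arbitrarily often. In this section we find a quasi-conformal change of coordinates after which all first entry maps to $V$ are conformal. Only then do we fill in $V$.

The difficulty is that the pre-images of $V$ are dense in the wall. When we correct the map on one of them, we disturb infinitely many smaller ones around it. Folding the wall prevents these disturbances from adding up.

\subsection{Folding a triangle}
For a $C^2$ local diffeomorphism $\Phi$ we put $N(\Phi)=\norm{D^2\Phi}/\norm{D\Phi}$.

\begin{definition}
Let $T$ be a grid triangle. An orientation-preserving $C^2$ embedding $\Phi\colon P_1(T)\to\R^3$ is \emph{$C$-tame} if $K(D\Phi)\leq C$ and $N(\Phi)\diam T\leq C$ at every point.
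\end{definition}

\begin{proposition}\label{prop:fold}
For every $C$ there are $\kappa\in(0,1]$, $q\in\N$ and $K'$ with the following property. If $\Phi$ is $C$-tame on $P_1(T)$, then there is a $K'$-quasi-conformal homeomorphism $\sigma$ of $\R^3$, equal to the identity outside $P_1(T)$, such that $\Phi\circ\sigma$ is a similarity on $P_\kappa(S^{(q)})$ for every grid triangle $S\subset T$.
\end{proposition}

We first treat a linear map and a single bipyramid. In the next lemma the grid is scaled to have side length one, with a vertex at $0$.

\begin{lemma}\label{lem:chimney}
For every sufficiently large $K$ there are $\kappa$, $R_0$ and $K_1$ with the following property. Let $A$ be a linear map of $\R^3$ with $\det A>0$ and $K(A)\leq K$. Then there is a piecewise linear $K_1$-quasi-conformal homeomorphism $\Psi$ of $\R^3$ such that
\begin{enumerate}
\item $\Psi=A$ outside $B(0,R_0)$;
\item on the bipyramid $P_\kappa(S)$ of each unit triangle $S$, the map $\Psi$ either equals $A$ or is affine with distortion at most $K/2$;
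\item $\Psi$ is a similarity on $P_\kappa(S)$ if $0\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
After post-composing with a similarity, we may assume that $A$ restricts to a symmetric positive definite map $B\colon\C\to\C$ of determinant one. Its eigenvalues lie in $[K^{-1/2},K^{1/2}]$. Let $l$ be a large integer and $B_j=B^{1-j/l}$. Let $\Hex(r)$ be the regular hexagon with center $0$, side length $r$, and sides parallel to the grid.

We map $\C$ to a plane with a tall chimney. Put
\[
\Psi(u)=\begin{cases}
(Bu,0),&u\notin\inte\Hex(2^l),\\
(2^jB_ju,\ j2^l),&u\in\partial\Hex(2^{l-j}),\ 0\leq j\leq l,\\
(2^lu,\ l2^l),&u\in\Hex(1).
\end{cases}
\]
The annulus between $\partial\Hex(2^{l-j})$ and $\partial\Hex(2^{l-j-1})$ consists of six trapezoids, each made of three equilateral triangles. We extend $\Psi$ affinely to these triangles.

Suppose for a moment that $B_{j+1}$ is replaced by $B_j$. Up to scaling, the annulus is then mapped homeomorphically onto the side of the prism of height one over $B_j\Hex(1)$. On each trapezoid the map is a fixed piecewise linear homeomorphism onto the unit square, followed by a stretch of one side by a factor in $[K^{-1/2},K^{1/2}]$. So its distortion is at most $C_0\sqrt K$, with an absolute constant $C_0$.

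For large $l$ the actual map is a small perturbation of this one. So it embeds the annulus, with distortion at most $2C_0\sqrt K\leq K/2$. Different annuli occupy different ranges of heights. Hence $\Psi\colon\C\to\R^3$ is a piecewise linear embedding.

Next we extend $\Psi$ to the bipyramids. Outside $\Hex(2^l)$ we use $A$. For a unit triangle $S\subset\Hex(2^l)$ we send the vertical unit vector to the positive normal of $\Psi(S)$ of length $\norm{D\Psi|_S}$. This gives (ii) and (iii). For small $\kappa$ the result is an embedding of the union of all bipyramids.

Take a large cube centered at $0$, and put $\Psi=A$ on its boundary and outside it. The parts of the cube above and below the bipyramids are two piecewise linear balls, and $\Psi$ embeds their boundaries. By Alexander's theorem and coning, $\Psi$ extends to a piecewise linear homeomorphism of $\R^3$.

It remains to see that the constants depend only on $K$. Triangulate the cube so that $\Psi$ is affine on each simplex and the bipyramids form a subcomplex. For a normalized map $A'$ near $A$, use the formulas for $A'$ on the bipyramids and on the boundary, and keep the images of all other vertices. This is again a homeomorphism, with almost the same distortion. Since the normalized maps $A$ form a compact set, the lemma follows.
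\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fold}]
Apply Lemma~\ref{lem:chimney} with some $K\geq2C$, and write $P=P_\kappa$. The constants $C_1$, $\epsilon_0$ and $q_0$ will be chosen in this order, depending only on $K$ and $\kappa$. Call an orientation-preserving $C^2$ embedding $\Phi$ of $P(S)$ \emph{$\epsilon$-good} if
\[
N(\Phi)\diam S\leq\epsilon\quad\text{and}\quad K(D\Phi)\leq K-2C_1\epsilon .
\]

\begin{claim}
Let $\Phi$ be $\epsilon$-good on $P(S)$, where $\epsilon\leq\epsilon_0$. Then $\Phi$ can be changed on a compact subset of $\inte P(S)$ to a $\max\{K,K_1\}$-quasi-conformal embedding with the following properties. It is a similarity on $P(S^{(q_0)})$, and it is $\epsilon/2$-good on $P(S')$ for each grid triangle $S'\subset S$ that is $q_0$ levels deeper than $S$.
\end{claim}

To prove this, let $A$ be the first order Taylor polynomial of $\Phi$ at the center of $S$. Scale so that $\diam S=1$ and $\norm{DA}=1$. Then $\norm{\Phi-A}_{C^2}\lesssim\epsilon$. Fix a cut-off function $\chi$, supported in $\inte P(S)$ and equal to $1$ on a ball $B$ around the center. Put $\Phi'=\Phi+\chi(A-\Phi)$.

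For small $\epsilon_0$ the derivative of $\Phi'$ is close to $DA$ on the convex set $P(S)$, so $\Phi'$ is an embedding. For a suitable $C_1$ it satisfies
\[
N(\Phi')\leq C_1\epsilon\quad\text{and}\quad K(D\Phi')\leq K(D\Phi)+C_1\epsilon .
\]
We require $2C_1\epsilon_0\leq K/2$ and $2^{q_0}\geq2C_1$. Then $\Phi'$ is $\epsilon/2$-good on every $P(S')$.

On $B$ we have $\Phi'=A$. There we replace $A$ by the map of Lemma~\ref{lem:chimney}, scaled so that the triangles $S'$ are the unit triangles and $0$ is a vertex of $S^{(q_0)}$. For large $q_0$ this only affects a ball so small that every $P(S')$ meeting it lies in $B$. On these bipyramids the new map is affine with distortion at most $\max\{K(DA),K/2\}$. This proves the claim.

\smallskip
We also require $2^{-q_0}C\leq\epsilon_0$. Counting levels from $T$, the given map is then $\epsilon_0$-good on all bipyramids of level $q_0$. Apply the claim to all of them, then to all bipyramids of level $2q_0$, and so on. Whenever the map is already a similarity on a bipyramid, we leave it unchanged there.

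This gives maps $\Phi_j$ with the same boundary values as $\Phi$. A change at one level only affects the bipyramids of that level, so every $\Phi_j$ is $\max\{K,K_1\}$-quasi-conformal. Let $\sigma$ be a subsequential limit of $\Phi^{-1}\circ\Phi_j$, extended by the identity. Then $\Phi\circ\sigma$ is a similarity on $P(S^{(q_0)})$ whenever the level of $S$ is a positive multiple of $q_0$. For an arbitrary $S$, one of $S^{(1)},\dots,S^{(q_0)}$ has such a level. So we may take $q=2q_0$.
\end{proof}

\subsection{First entry maps}
Let $\Pi\subset\Delta$ consist of $u_0$, the three cone points, and the projections of the points $u_0+4^j/\zeta_c$. Here $j\in\Z$, and $\zeta_c\neq0$ is as in Lemma~\ref{lem:psi}. Every grid vertex is eventually mapped to a cone point. Hence $\Pi$ accumulates only at $u_0$. It is forward invariant under $L$, contains no pole, and does not depend on $\eta$.

Choose grid triangles $T_a$ centered at the poles, all of the same level. Their circumradius $R<\frac1{10}$ is taken so small that $B(a,10R)\cap\Pi=\emptyset$. Let $\mathcal P$ be the union of all copies of the sets $\iota(\inte P_1(T_a))$. Then $\mathcal P\subset\cN\cap\{\abs\zeta\leq\eta\}$, and $V_a\subset\mathcal P$ for small $\eta$.

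\begin{lemma}\label{lem:entry}
There is $C$, independent of $\eta$, such that the following holds for small $\eta$. The set of points whose $G$-orbit meets $\mathcal P$ is a disjoint union of sets $\Phi(\inte P_1(T_a))\subset\cN$, where
\begin{enumerate}
\item $G^k\circ\Phi=\iota$, and $k\geq0$ is the time of first entry to $\mathcal P$ for all points of the set;
\item $h_0\circ\Phi$ is $C$-tame;
\item if the set meets $\partial\cB$, then $h_0\circ\Phi$ is a M\"obius transformation.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $x_0,\dots,x_k$ be an orbit that first enters $\mathcal P$ at time $k$, say in $\iota(\inte P_1(T_a))$. It lies in $\cN$, where $H$ is the identity. Let $l\leq k$ be the first time with $x_l\in\cB$. From then on the orbit stays in $\cB$, and $\iota^{-1}$ turns it into an orbit of $(u,v)\mapsto(Lu,4v)$.

Pull back $B(a,10R)$ and $P_1(T_a)$ along this part of the orbit. At each time $j\geq l$ we obtain a flat disk disjoint from $\Pi$ and a bipyramid $P_1(S_j)$. On the concentric disk of half the radius, the distance to $u_0$ varies at most by the factor $3$. Let $D_j$ be the image of this smaller disk under $\eta\theta$. Then $D_j\subset\{\abs\zeta\leq3b\}$.

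For $j<k$ the grid triangle $S_j$ is not contained in any $T_{a'}$, since $x_j\notin\mathcal P$. So its interior is disjoint from all $T_{a'}$, and $\iota(\inte P_1(S_j))$ avoids $\mathcal P$. By \eqref{eq:g} this set lies in $\cN$.

For $j<l$ let $D_j$ be the component of $\psi^{-1}(D_{j+1})$ that contains the base point of $x_j$. We claim that
\begin{equation}\label{eq:avoid}
D_j\cap\{\abs\zeta\leq b/3\}=\emptyset\quad\text{for }j<l .
\end{equation}
As this set is forward invariant under $\psi$, it suffices to consider $j=l-1$. The disk $\{\abs\zeta\leq12b\}$ is a component of $\psi^{-1}(\{\abs\zeta\leq3b\})$. So either $D_{l-1}$ is disjoint from it, or $D_{l-1}=4D_l$. In the second case $D_l$ contains a point with $\abs\zeta>b/4$, because $x_{l-1}\notin\cB$. Then $D_l\subset\{\abs\zeta>b/12\}$, and \eqref{eq:avoid} follows.

No $D_j$ with $j<l$ contains a critical point of $\psi$. Otherwise $D_l$ would contain $0$, or a point $4^{-i}\zeta_c$ of modulus greater than $b/12$. Since $\eta$ is a power of $\frac14$, these points belong to $\eta\theta(\Pi)$. Hence $\psi^{l-j}\colon D_j\to D_l$ is a homeomorphism.

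By \eqref{eq:avoid} we have $G_3=G_2$ over these disks. This map sends the vertical segments $\{\abs\tau\leq\frac12\}$ homeomorphically onto such segments. So we can pull the bipyramid back to time $0$. The pull-backs lie in $\cN$ by Lemma~\ref{lem:monotone}, and they avoid $\mathcal P$ by \eqref{eq:avoid}. This defines $\Phi$. Distinct inverse branches with the same $k$ have disjoint images, and so do branches with different $k$.

\smallskip
(ii) For maps of bounded distortion we have
\begin{equation}\label{eq:chain}
N(\Psi\circ\Phi)\lesssim N(\Phi)+(N(\Psi)\circ\Phi)\,\norm{D\Phi}.
\end{equation}
For a tame map on the fixed set $P_1(T_a)$ we also have $\norm{D\Phi}\asymp\diam\Phi(T_a)$. In particular, smooth changes of coordinates on compact sets preserve tameness. We follow the construction of $\Phi$ in three steps. No constant will depend on $\eta$.

At time $l$ we have a similarity followed by $\eta\Theta$. Near $u_0$ and near the cone points the map \eqref{eq:Theta} is homogeneous, and elsewhere it is smooth. So $N(\Theta)\lesssim1/\dist(u,\Pi)$ on $\{\abs v\leq g(u)/4\}$. Since $\dist(S_l,\Pi)\geq\diam S_l$, the map at time $l$ is tame.

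Let $i\leq l$ be the first time at which the base of the pulled back bipyramid meets $X_1$. Some iterate $\psi^{n_1}$ maps $X_1$ into $\{\abs\zeta\leq b/3\}$. So $l-i\leq n_1$ by \eqref{eq:avoid}, and $D_i,\dots,D_l$ lie in a fixed compact subset of $\cF$. Over this set $G_2$ is a local diffeomorphism for $\abs\tau\leq\frac12$, except above the critical points of $\psi$. There it equals $(W_d(\xi),\tau)$ in smooth coordinates. Thus its inverse branches have bounded distortion, and $N$ is at most a constant divided by the distance of the base point from the critical values over which the branch winds.

At each of these times the base map is a quasi-conformal embedding of $B(a,5R)$ with bounded distortion, and it omits those critical values. By the distortion theorem for quasi-conformal maps, their distance from the image of $T_a$ is at least a fixed multiple of the diameter of that image. Applying \eqref{eq:chain} at most $n_1$ times, we see that the map at time $i$ is tame.

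If $i>0$, then the base at time $i$ is disjoint from $X_0$. The remaining inverse branch is $(z,y)\mapsto(\gamma(z),\gamma^\#(z)y)$, where $\gamma$ is a branch of $f^{-i}$. On our compact subset of $\cF$ the function $w$ is bounded below. So by Lemma~\ref{lem:w} the branch $\gamma$ is univalent on a disk of definite radius about each base point, and it omits $f(X_0)$. By Koebe's theorem both the distortion and $N$ are bounded for this map. Hence $\Phi$ is tame.

Finally, for small $\eta$ the set $\cN$ has a definite distance from the set where $h_0$ is not smooth. So $h_0\circ\Phi$ is tame.

\smallskip
(iii) Choose $x_0\in\partial\cB$. Then $l=0$, the image of $\Phi$ lies in $\{b/3\leq\norm x\leq3b\}$, and $\Phi$ is a similarity followed by $I$. Now apply Lemma~\ref{lem:h0}.
\end{proof}

\subsection{Uniform quasi-regularity}
Let $\kappa$ and $q$ be given by Proposition~\ref{prop:fold} for the constant $C$ of Lemma~\ref{lem:entry}. We now fix $\eta$ so small that, in addition to the earlier requirements,
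\begin{equation}\label{eq:delta}
\{(a+u,v):\norm{(u,v)}\leq\delta\}\subset\inte P_\kappa(T_a^{(q)})\quad\text{for every pole }a .
\end{equation}

For each branch $\Phi$ in Lemma~\ref{lem:entry}, let $\sigma_\Phi$ be the map that Proposition~\ref{prop:fold} gives for $h_0\circ\Phi$. If $h_0\circ\Phi$ is a M\"obius transformation, we take the identity instead. Define
\[
h=h_0\circ\Phi\circ\sigma_\Phi\circ\Phi^{-1}\ \text{ on }\Phi(\inte P_1(T_a)),\qquad h=h_0\ \text{ elsewhere}.
\]
These changes have disjoint supports. Making finitely many of them gives quasi-conformal homeomorphisms with a uniform bound on the distortion. So their limit $h$ is a quasi-conformal homeomorphism of $\Sp^3$. It is the identity on $\CDach$ and on $\{\abs t<\frac12\}$, and it equals $h_0$ on $\partial\cB$.

By \eqref{eq:pole} and Lemma~\ref{lem:h0}, the map $h\circ G\circ\iota$ agrees on $\iota^{-1}(\partial V_a)$ with an orientation-preserving M\"obius transformation $M_a$. By \eqref{eq:delta}, applied to the branch $\Phi=\iota$, the map $h\circ\iota$ is a M\"obius transformation on $\iota^{-1}(V_a)$. We define
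\[
F_1=\begin{cases}
h\circ G\circ h^{-1}&\text{on }\Sp^3\setminus h(V),\\
M_a\circ(h\circ\iota)^{-1}&\text{on }h(V_a).
\end{cases}
\]
The two formulas agree on the Lipschitz surfaces $\partial h(V_a)$. So $F_1\colon\Sp^3\to\Sp^3$ is quasi-regular. It extends $f$, it is conformal on $h(V)$, and it equals $G$ on the invariant set $\{\abs t<\frac12\}$.

\begin{proposition}\label{prop:F1}
Let $Z$ be as in Proposition~\ref{prop:G}. Then there is $K$ such that $K(DF_1^k(x))\leq K$ whenever $x,\dots,F_1^{k-1}(x)\notin Z$.
\end{proposition}

\begin{proof}
We first show that the first entry maps to $h(V)$ are conformal. Suppose that $G^k(x)\in V_{a'}$. Then $x=\Phi(x')$ for a branch $\Phi$ with entry time $k'\leq k$ and a point $x'\in\inte P_1(T_a)$. From time $k'$ on, the orbit lies in $\cB\cap\cN$. Hence
\[
G^k\circ\Phi=\iota\circ E^{k-k'}\quad\text{near }x' .
\]
Let $S$ be the pull-back of $T_{a'}$ under $L^{k-k'}$ that contains the base point of $x'$. It is a grid triangle which meets $\inte T_a$ and is not larger than $T_a$, so $S\subset T_a$. By \eqref{eq:delta} we have $x'\in\inte P_\kappa(S^{(q)})$. Therefore all three factors in
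\[
F_1^k=(h\circ\iota)\circ E^{k-k'}\circ(h\circ\Phi)^{-1}
\]
are conformal near the relevant points.

Now split an orbit segment of $F_1$ right after its last visit to $h(V)$. The first part is a composition of first entry maps and of steps in $h(V)$, so it is conformal. The second part is conjugate by $h$ to an orbit segment of $G$. We may assume that $Z\subset\{\abs t<\frac12\}$. Then this segment avoids $V\cup Z$, and Proposition~\ref{prop:G} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} if no critical point is periodic]
By Proposition~\ref{prop:F1} with $Z=\emptyset$, the map $F=F_1$ is uniformly quasi-regular. Clearly $J\subset J(F)$. By Proposition~\ref{prop:G}, each attracting cycle of $f$ attracts a neighborhood in $\Sp^3$ uniformly. So $\cF$ lies in the Fatou set of $F$.
\end{proof}

\section{Removing the assumption that no critical point is periodic}\label{sec:super}

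Near the points of a super-attracting cycle we now write $x=(\xi,y)$. By the choice of the metric, $F_1$ is given there by the homogeneous map
\[
A_d(\xi,y)=\mu^{d-1}\cdot\big(W_d(\xi),\,dy\big),\qquad\mu=\mu(\abs\xi,\abs y).
\]
Here $d$ is the local degree of $f$, and $A_1$ is the identity. Compositions of these maps have unbounded distortion. We will replace them by Mayer's power maps.

\subsection{Power maps}
The real line projects onto the common boundary of the two faces of $\Delta$, and identifies it with $\R/300\Z$. Choose a bi-Lipschitz homeomorphism $j$ from $\Delta$ onto the unit sphere of $\C\times\R$ with $j(u)=(e^{2\pi iu/300},0)$ for real $u$. Following \cite{May}, we define
\[
\Lambda_d(r\,j(u))=r^d\,j(L_du),\qquad r\geq0,\ u\in\Delta .
\]
These maps are quasi-regular with a constant independent of $d$. They satisfy $\Lambda_d\circ\Lambda_{d'}=\Lambda_{dd'}$ and $\Lambda_d(\xi,0)=(\xi^d,0)$.

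\begin{lemma}\label{lem:fill}
For $d\geq2$ there is a quasi-regular map $Q_d\colon\R^3\to\Sp^3$ with the following properties.
\begin{enumerate}
\item We have $Q_d=\Lambda_d$ on $\{\abs x\leq1\}$, $Q_d=A_d$ on $\{\mu\geq4\}$, and $Q_d(\xi,0)=(\xi^d,0)$.
\item The shell between these sets contains finitely many closed bi-Lipschitz balls $\Sigma_i$, whose interiors are disjoint from each other and from $\{y=0\}$. The map $Q_d$ is bounded on the rest of the shell, and it maps each $\Sigma_i$ homeomorphically onto the complement of a bounded domain.
\end{enumerate}
\end{lemma}

\begin{proof}
The plane $\{y=0\}$ cuts the shell into two bi-Lipschitz balls. Let $\Sigma$ be one of them. Condition (i) prescribes $Q_d$ on $\partial\Sigma$. Its values lie in the union of the unit sphere, the convex surface $A_d(\{\mu=4\})$, and the plane annulus between them. After a radial bi-Lipschitz change of the target, the two surfaces are boundaries of concentric cubes.

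Triangulate this union by Euclidean triangles, so that the finitely many branch values are vertices. Pull the triangulation and its flat metric back to $\partial\Sigma$. The boundary map distorts lengths of curves by a bounded factor. So $\partial\Sigma$ is bi-Lipschitz equivalent to the resulting polyhedral sphere, and $\Sigma$ to the cone over it.

Choose a point $o$ that lies in none of the planes spanned by the image triangles. Send the apex of the cone to $o$, and extend affinely to each tetrahedron. Let the $\Sigma_i$ be the tetrahedra on which this map reverses orientation. On each $\Sigma_i$ we post-compose with the radial inversion in the boundary of its image, centered at an interior point. This does not change the values on $\partial\Sigma_i$.

The resulting map is Lipschitz in the spherical metric. It has positive Jacobian and bounded distortion almost everywhere. Undoing the change of the target, we obtain $Q_d$.
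\end{proof}

Let $r>0$ be small. Let $Z$ be the union of the sets $\{\mu\leq4r\}$ around the periodic critical points. Let $\cT$ be the union of the balls $\{\abs x\leq r\}$ around all points of the super-attracting cycles. By the disk theorem, each chart $x$ extends from a fixed small ball to a diffeomorphism of $\Sp^3$. So we may define a quasi-regular extension of $f$ by
\[
F_2(x)=r^dQ_d(x/r)\ \text{ on }Z,\qquad F_2=F_1\ \text{ elsewhere}.
\]
The set $\cT$ is forward invariant. On it the iterates of $F_2$ are of the form $\Lambda_d$, so they have bounded distortion.

We keep the name $\Sigma_i$ for the scaled balls in $Z$. For a periodic critical point $p$, the image of the part of $Z$ near $p$ outside the interiors of the $\Sigma_i$ has size $O(r^2)$. So for small $r$ it lies in a round ball $B'$ about $f(p)$ whose double $B$ satisfies $\overline B\subset\cT$. Define the \emph{cores}
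\[
C_i=\Sigma_i\cap F_2^{-1}(\Sp^3\setminus B)\quad\subset\quad C_i'=\Sigma_i\cap F_2^{-1}(\Sp^3\setminus B').
\]
They are compact subsets of $\inte\Sigma_i$. Every point of $Z$ that lies in no $C_i$ is mapped into $\cT$.

\begin{lemma}\label{lem:cores}
After pre-composing $F_2$ on each $\Sigma_i$ with a bi-Lipschitz homeomorphism that fixes $\partial\Sigma_i$, we may assume that no orbit of a branch point of $F_2$ meets a set $C_i'$.
\end{lemma}

\begin{proof}
We first show that the $F_1$-orbits of the branch points of $F_1$ meet $Z\setminus\inte\cT$ in a subset of a compact null set. The map $F_1$ is locally injective on the closure of $h(V)$, and $h$ is the identity on $Z$. So it suffices to consider $G$, and to check that its branch orbits avoid $V$.

A branch point of $G$ in $\cN$ lies above a critical point of $\psi$ or, in the chart $\iota$, above a critical point of $L$. While its orbit stays in $\cN$, it lies on finitely many vertical segments. These avoid $V$ by the definition of $\Pi$ and $T_a$. The rest of the branch orbits is contained in the forward orbit of a compact null set in the closure of the complement of $\cN$, and so it avoids $V$ as well.

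Points of this compact set with $\nu>0$, and points of $J$, never reach $Z$. The remaining points form a compact set over $\cF$ with $\nu\leq-\frac18$. It converges uniformly to the attracting cycles by Proposition~\ref{prop:G}. So only finitely many of its images meet $Z\setminus\inte\cT$, as required.

Hence each $\inte\Sigma_i$ contains a ball that these orbits avoid. We choose the homeomorphism so that the new set $C'_i$ lies in this ball. The $F_2$-orbit of a branch point follows $F_1$ until it first meets $Z$. At that time it is in no $C_i'$; for branch points in $Z$ this holds because $F_2$ is injective on $\Sigma_i$. Afterwards it stays in $\cT$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:cores}, the map $F_2^{k+1}$ sends each component of $F_2^{-k}(\inte C_i')$ homeomorphically onto the round ball $\Sp^3\setminus\overline{B'}$. Since $F_2(\partial C_i')\subset\cT$, any two such components are nested or disjoint. Consider those components on which $k$ is the time of first entry to $\bigcup_i\inte C_i'$. They are pairwise disjoint, and they are disjoint from the invariant set $\cT\cup\CDach$. Let
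\[
\Psi\colon\Sp^3\setminus\overline{B'}\to\Sp^3
\]
run over the corresponding inverse branches of $F_2^{k+1}$.

Before time $k$ these orbits avoid $Z$, since otherwise they would end up in $\cT$. So the maps $\Psi$ are uniformly quasi-conformal by Proposition~\ref{prop:F1}. By Theorem~\ref{thm:annulus} we can change each $\Psi$ on a compact set to a map $\widetilde\Psi$ that is a M\"obius transformation on $\Sp^3\setminus B$. The maps $\widetilde\Psi$ are again uniformly quasi-conformal.

Let $\widetilde h=\widetilde\Psi\circ\Psi^{-1}$ on the image of each $\Psi$, and let $\widetilde h$ be the identity elsewhere. As before, $\widetilde h$ is a quasi-conformal homeomorphism of $\Sp^3$. With $\mathcal C=\bigcup_iC_i$ we define
\[
F=\begin{cases}
\widetilde h\circ F_2\circ\widetilde h^{-1}&\text{on }\Sp^3\setminus\widetilde h(\mathcal C),\\
F_2\circ\widetilde h^{-1}&\text{on }\widetilde h(\mathcal C).
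\end{cases}
\]
The two formulas agree on $\widetilde h(C_i'\setminus\inte C_i)$, because $\widetilde h$ is the identity on $\overline B$. So $F$ is quasi-regular, and it extends $f$.

Suppose that the $F_2$-orbit of $x$ first meets $\mathcal C$ at time $k$, at an interior point. Then $k$ is also its time of first entry to $\bigcup_i\inte C_i'$. So near $\widetilde h(x)$ we have $F^{k+1}=\widetilde\Psi^{-1}$, which is a M\"obius transformation.

Thus almost every orbit segment of $F$ is conformal up to and including its last visit to $\widetilde h(\mathcal C)$. The rest is conjugate by $\widetilde h$ to an orbit segment of $F_2$ that avoids $\mathcal C$. This consists of a segment of $F_1$ that avoids $Z$, at most one further step, and a segment in $\cT$. Each of the three parts has bounded distortion. Hence $F$ is uniformly quasi-regular.

Each attracting cycle of $f$ still attracts a neighborhood in $\Sp^3$ uniformly. Therefore $J(F)\cap\CDach=J(f)$.
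\end{proof}

\end{document}
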